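# ON SELF-SIMILAR JETS FROM THE CORNERS OF 2D SURFACE WATER WAVES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the 2D water wave equation starting from a wedge of any obtuse or re-entrant angle. The initial velocity is the singular one that such a corner generically carries, taken with the sign that stretches the fluid along the bisector. The solutions are self-similar, do not self-intersect, and satisfy the Taylor sign condition. An obtuse crest turns at once into a cusp, and a V-shaped trough at once ejects an infinitely long jet of finite energy.

## 1. INTRODUCTION

This paper asks what becomes of a corner on a water surface when its angle is not acute.

Let an ideal irrotational fluid of density one fill a plane region $\Omega(t)$, whose boundary $\Sigma(t)$ moves with the fluid. With gravity $-\mathfrak g\mathbf k$ and no surface tension, the velocity and pressure satisfy

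$$\begin{cases}\mathbf v_t+\mathbf v\cdot\nabla\mathbf v=-\mathfrak g\mathbf k-\nabla P&\text{in }\Omega(t),\\ \operatorname{div}\mathbf v=\operatorname{curl}\mathbf v=0&\text{in }\Omega(t),\\ P=0&\text{on }\Sigma(t).\end{cases}\tag{1.1}$$

The Taylor sign condition, which rules out the Rayleigh–Taylor instability, reads

$$-\partial P/\partial\mathbf n>0\quad\text{on }\Sigma(t),\tag{1.2}$$

where $\mathbf n$ is the outer normal. Wu [14] proved that (1.2) holds for smooth waves on deep water and that (1.1) is then locally wellposed. Kinsey and Wu [8] and Wu [16] extended the theory to crests of angle less than $90^\circ$, and Agrawal [1] showed that in this class the angles never change. Córdoba, Enciso and Grubic [4] allow the angle to vary, again below $90^\circ$. Beyond that threshold there is no Cauchy theory. The classical examples are special: the $120^\circ$ crest of the extreme Stokes wave [2], and the wedges with linear velocity of Longuet-Higgins [11], which violate (1.2) when they are obtuse.

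Self-similar solutions are the natural building blocks at a corner. The starting point of this work is Wu's study [15] of solutions of the form $t\zeta(\alpha/t)$ with an acute crest. The same scaling governs the entry of a solid wedge into water [5, 12]. An obtuse or re-entrant corner, however, imposes a different scaling, which depends on its angle. Self-similar jets driven by singular velocities have been computed numerically in impact problems [7, 13]. Liu and Pego [10] found numerical evidence for self-similar flows that round off a wedge with a power law velocity. With surface tension, existence was recently proved for wedges at rest with angle close to $180^\circ$ [3].

We construct self-similar jets for every obtuse and every re-entrant angle, as part of a two-parameter family. There is no smallness assumption. To our knowledge, no solution of (1.1) with these data was known. Section 2 identifies the data, the theorems are stated in Section 3 and discussed in Section 4, and Section 5 contains the proofs.

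## 2. SIMILARITY LAWS AT A CORNER

Write $z=x+iy$. Passing to a freely falling frame removes gravity from (1.1). We therefore set $\mathfrak g=0$ and place the corner along the real axis:

$$S_\mu=\{|\arg z|<\gamma\},\qquad \gamma=\mu\pi/2,\qquad 0<\mu<2 .$$

Consider a flow of finite energy whose domain coincides with $S_\mu$ near $0$. Suppose that its potential is continuous on the surface, and smooth on each side up to the vertex. If $1/2<\mu<2$ and $\mu\ne1$, separation of variables shows that the potential is

$$\text{an affine function}+c\operatorname{Re}z^{1/\mu}+o(|z|^{1/\mu}).$$

The affine part is removed by a Galilean transformation. The velocity gradient of the next term is unbounded precisely when the angle exceeds $90^\circ$. Magnifying the corner, as in [15, §2], leads to the data

$$\Omega(0)=S_\mu,\qquad \bar{\mathbf v}(z,0)=c'z^{k-1},\qquad k=1/\mu .$$

Only the sign of the real constant $c'$ survives rescaling. We treat the sign for which the bisector is stretched, and we allow more general exponents:

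$$\bar{\mathbf v}_0(z)=\frac{z^{k-1}}{k-1},\qquad 0<k<2,\quad k\ne1,\quad k\mu\le1.\tag{2.1}$$

The restriction $k>0$ means that the energy is locally finite. The restriction $k<2$ means that the velocity is not Lipschitz. The data are invariant under the similarity law of [15] with $s=2-k$, so lengths should scale like $t^\beta$, where

$$\beta=\frac1{2-k}\in(\tfrac12,\infty)\setminus\{1\},\qquad 2\beta-1=k\beta .$$

## 3. SELF-SIMILAR JETS

We look for solutions of the form

$$\Omega(t)=t^\beta\Omega,\qquad \bar{\mathbf v}=t^{\beta-1}f(z/t^\beta),\qquad P=t^{2\beta-2}p(z/t^\beta),\tag{3.1}$$

where $f=dW/dz$ is holomorphic. In the similarity variable, and in the time $\ln t$, particles move with velocity $-G$, where $G=\beta z-\bar f$. By Bernoulli's law, (1.1) becomes

$$\begin{cases}p=\operatorname{Re}\big(\beta zf-(2\beta-1)W\big)-\frac12|f|^2&\text{in }\Omega,\\ p=0\ \text{ and }\ G\text{ is tangent}&\text{on }\partial\Omega .\end{cases}\tag{3.2}$$

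We parametrize $\Omega$ by a conformal map $Z$ of the strip $\{w=\xi+i\eta:|\eta|<\pi/2\}$ and put $F=f\circ Z$. We keep the names $W,p,G$ in this variable, so that $W'=FZ'$ and $G=\beta Z-\bar F$. The functions $Z,F,W$ are always taken real on the real axis, with $Z'>0$ there. If the surface particles move toward $\xi=-\infty$, the boundary conditions are

$$G=bZ'\ \text{ with }b>0,\qquad p=0.\tag{3.3}$$

**Theorem 3.1** (Existence). *Let $0<\mu<2$, and let $k$ be as in (2.1). Then (3.2) has a solution with the following properties.*

1. *$\Omega=\{x>X(|y|)\}$, where $X$ is smooth on $(0,\infty)$, $X''<0$ and $X'(\infty)=\cot\gamma$. The function $f$ is smooth up to the two curves $x=X(|y|)$, $y\neq0$. We have $p>0$ in $\Omega$, and $\partial p/\partial\mathbf n<0$ on these curves.*

2. *If $k>1$ then $X(0)=0$, and if $k<1$ then $X(0)=-\infty$. As $x\to X(0)$, the half-width $y(x)$ of the jet and the velocity in it satisfy*
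$$y(x)=(C_0+o(1))\,|x|^{\frac{3-k}{k-1}},\qquad f(z)/z\to1,\tag{3.4}$$
*with $C_0>0$.*

3. *$z^{1-k}f(z)\to1/(k-1)$ as $z\to\infty$ in any closed subsector of $S_\mu$. Moreover, $\Omega$ is the union of a set on which $|f|\le C|z|^{k-1}$ and a set on which $1+|f|^2$ is integrable.*

**Theorem 3.2** (The initial value problem). *With this profile, (3.1) solves (1.1) with $\mathfrak g=0$ for all $t>0$. It satisfies (1.2) except at the tip of the cusp, if there is one. As $t\downarrow0$,*

$$\mathbf 1_{\Omega(t)}\to\mathbf 1_{S_\mu}\quad\text{and}\quad \mathbf 1_{\Omega(t)}\mathbf v(\cdot,t)\to\mathbf 1_{S_\mu}\mathbf v_0\qquad\text{in }L^2_{\rm loc}(\mathbb R^2),$$

*and every surface particle converges to a point of $\partial S_\mu$. In particular, this holds with $k=1/\mu$ for every angle $\mu\pi\in(\pi/2,\pi)\cup(\pi,2\pi)$.*

**Remark 3.3.** Letting the solution fall freely gives a solution with the same data for any $\mathfrak g$ and any orientation of the wedge. The axis of symmetry can also be regarded as a vertical wall. Half of the solution then describes a jet running along the wall, from any initial contact angle in $(45^\circ,180^\circ)$ other than $90^\circ$.

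## 4. DISCUSSION

Take $k=1/\mu$. A crest of $120^\circ$ has $\beta=2$ and turns into a cusp $y\simeq x^3$. A trough with fluid angle $270^\circ$ has $\beta=3/4$ and ejects a jet of half-width $y\simeq|x|^{-7}$.

The theorems also apply to acute crests, with any $1<k<2$. Thus a velocity that is Hölder continuous, with exponent arbitrarily close to one, can make an acute angle jump to zero. This contrasts with the rigidity in [1].

Reversing time gives self-similar singularities of (1.1) with locally finite energy and positive pressure. For $k>1$ and $t\uparrow0$, a cusp opens into a corner. For $k<1$, the surface is smooth when $t<0$, and near the origin the velocity and curvature blow up at least like $|t|^{\beta-1}$ and $|t|^{-\beta}$. In this case the velocity is also unbounded at the far end of the jet at each time.

For $\beta=1$, Wu [15] determines the product $F'Z'$ explicitly, and the monotonicity of the tangent angle follows. For $\beta\ne1$ we have no such formula. We use instead the quantity

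$$\ell=\frac{(\beta-1)F}{\bar G},\qquad\text{for which}\qquad \frac{\bar\ell}{1-\bar\ell}=\frac{\beta-1}{\beta}\,\frac{t\mathbf v}{z-t\mathbf v}.$$

Positivity of the pressure keeps $\ell$ in a half-disc, and this forces the tangent angle to be monotone. The link between pressure and convexity is known for wedge entry [12]. To preserve it in an approximate problem, we close the strip with two caps and impose (3.3) on the whole boundary. Fluid passes through the caps, but the pressure vanishes on them. We solve this problem by continuation from constant functions, using the familiar device of preserving a sign by Hopf's lemma. Then we send the caps to infinity.

Our solutions occupy an unbounded region and have infinite total energy. We do not prove that they are unique or stable, or that they describe a finite energy wave near its corner. We also do not treat the opposite sign in (2.1).

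## 5. THE PROOF OF THE MAIN THEOREMS

We use the following form of the homotopy invariance of the degree [9].

**Theorem 5.1** (Leray–Schauder). *Let $\mathcal O$ be an open subset of a Banach space $\mathcal X$, let $u_0\in\mathcal O$, and let $\mathcal K:\mathcal O\to\mathcal X$ be continuous and locally compact. Let $\mathcal S$ be a compact, relatively open subset of*
$$\{(\lambda,u)\in[0,\mu]\times\mathcal O:\ u=u_0+\lambda\mathcal K(u)\}$$
*which contains $(0,u_0)$. Then $\mathcal S$ contains a point with $\lambda=\mu$.*

We also use classical facts about holomorphic functions on smooth domains, together with their local versions; see [6].

**(F1)** Harmonic conjugation is bounded on $L^r$, $1<r<\infty$, and on Hölder spaces. Suppose that $\Phi$ is holomorphic, vanishes at a given interior point, and has bounded imaginary part. Then $\operatorname{Re}\Phi$ is bounded in $L^r$ on bounded boundary arcs and on line segments. The same holds for $e^{\pm\Phi}$ near an arc on which the oscillation of $\operatorname{Im}\Phi$ is less than $\pi/r$.

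**(F2)** (Lindelöf.) If the boundary values of a bounded holomorphic function have one-sided limits at a point, these limits agree, and the function tends to their common value. The point may be an end of a strip.

Fix $\gamma'\in(\gamma,\pi)$. Constants may depend on $\beta,\gamma,\gamma'$. We write $A\simeq B$ if $A/B$ is bounded above and below by positive constants.

### 5.1. Identities on the boundary

Let $D$ be a domain in the $w$-plane. On $\partial D$, let $\sigma$ be arclength and $T=T_1+iT_2$ the unit tangent, oriented so that the outer normal is $N=iT$. Put $\Gamma=(\beta-1)F$. The definition of $p$ gives

$$2\partial_wp=GF'-\Gamma Z',\qquad \Delta p=-2|F'|^2 .\tag{5.1}$$

Suppose that $Z'\ne0$, that $p\ge0$ in $D$, and that (3.3) holds on an arc of $\partial D$. On this arc write

$$G=qe^{i\theta},\quad \theta=\arg Z',\qquad \ell=\Gamma/\bar G=\ell_1+i\ell_2,\qquad a=-bq^{-2}\partial_Np\ge0 .$$

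From the definitions and (5.1),

$$bZ_\sigma=GT,\quad bF_\sigma=\bar G(\ell T+ia),\quad \beta(\beta-1)Z=(\bar\ell+\beta-1)G,\quad b\Gamma Z'=q^2\ell .\tag{5.2}$$

Hence $bG_\sigma/G=\beta T-\overline{\ell T}+ia$, that is,

$$b\theta_\sigma=(\beta+\ell_1)T_2+\ell_2T_1+a,\qquad bq_\sigma=q\big[(\beta-\ell_1)T_1+\ell_2T_2\big].\tag{5.3}$$

Similarly,

$$b(|\Gamma|^2)_\sigma=2(\beta-1)q^2\big(|\ell|^2T_1+a\ell_2\big).\tag{5.4}$$

Let $H=\beta Z\Gamma$. By (5.2), $\operatorname{Im}H=q^2\ell_2$ and

$$b\,\partial_N\operatorname{Im}H=b\operatorname{Re}H_\sigma=q^2\big[(2\beta-1)\ell_1+|\ell|^2\big]T_1+\big[a-(2\beta-1)T_2\big]\operatorname{Im}H .\tag{5.5}$$

Finally, let $M=q^2(\ell_1-|\ell|^2)=\operatorname{Re}H-\frac{\beta}{\beta-1}|\Gamma|^2$. Combining (5.4) and (5.5) gives

$$bM_\sigma=(2\beta-1)\big[MT_1-q^2(a+T_2)\ell_2\big].\tag{5.6}$$

The half-disc mentioned in Section 4 is

$$B=\{\ell:\ \ell_2\ge0,\ \ell_1>|\ell|^2\}.$$

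On the upper side $\eta=\pi/2$ of the strip we have $T=1$. There we use the variable $\tau$ with $d\tau=d\xi/b$, and a dot denotes $d/d\tau$. Along a particle path, $\tau=\text{const}-\ln t$.

If $\ell\in B$, then $\Xi=\ell/(1-\ell)$ lies in the first quadrant. From (5.2) and (5.3),

$$\dot\ell=-\ell(1-\ell)+ia(\ell+\beta-1),\qquad \dot\Xi=-\Xi+ia\big(\beta\Xi^2+(2\beta-1)\Xi+\beta-1\big).$$

Therefore $E=\operatorname{Re}\Xi+|\Xi|^2=\ell_1/|1-\ell|^2$ satisfies

$$\dot E=-E-|\Xi|^2-a(1+2\beta E)\operatorname{Im}\Xi\le-E .\tag{5.19}$$

We also obtain

$$(\arg\Xi)^{\displaystyle\cdot}=a\operatorname{Re}\Big(\beta\Xi+2\beta-1+\frac{\beta-1}{\Xi}\Big)\ge0\qquad\text{if }\beta>1.\tag{5.20}$$

### 5.2. A priori estimates

Let $I$ be an interval. We call $(Z,F)$ a *convex solution on $I$* if it is holomorphic for $\xi\in I$, $|\eta|<\pi/2$, is smooth up to the horizontal sides, satisfies (3.3) on these sides, and has the following properties:

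- $p\ge0$, $Z'\ne0$ and $|\arg Z'|\le\gamma'$;
- $\Gamma Z'$ lies in the closed first quadrant for $\eta\ge0$;
- $\theta\ge0$ and $\ell\in\overline B$ on the upper side.

We write $q(\xi),\theta(\xi),\ell(\xi),E(\xi)$ for values on the upper side. We write $\Gamma(\xi)$ and $\rho(\xi)=Z'(\xi)$ for values on the real axis. By (5.3) and (5.4), $\theta$ is nondecreasing and $|\Gamma|$ is monotone on the upper side. Either $\Gamma\equiv0$, or $\Gamma$ has no interior zeros and has bounded argument. By the Cauchy–Riemann equations, $\Gamma Z'$ is nondecreasing along the real axis.

**Lemma 5.2.** *Let $(Z,F)$ be a convex solution on $I$, and let $\xi_0,\xi_1\in I$ be at distance at least $2$ from its ends. Then*

$$|Z'(w)|\le C\rho(\xi_0),\quad |\Gamma(w)|\simeq\Gamma(\xi_0)\quad\text{for }|\xi-\xi_0|\le1,\qquad \rho(\xi_0)\le Cq(\xi_0).\tag{5.7}$$

*For $\Phi=Z'$, and for $\Phi=\Gamma\not\equiv0$,*

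$$\ln\frac{\Phi(\xi_1)}{\Phi(\xi_0)}=\frac2\pi\int_{\xi_0}^{\xi_1}\arg\Phi(\xi+i\pi/2)\,d\xi+O(1).\tag{5.8}$$

*Proof.* By (F1), $\ln|\Phi/\Phi(\xi_0)|$ is bounded in $L^1$ on horizontal and vertical segments near $\xi_0$. The $\xi$-derivative of its vertical average is $\frac2\pi\arg\Phi(\xi+i\pi/2)$. This gives (5.8).

The outer normal derivative of $\ln|Z'|$ is $-\theta_\xi\le0$. Its even reflection across each side is therefore subharmonic, which gives the first bound in (5.7). The function $\ln|\Gamma/\Gamma(\xi_0)|$ is monotone and bounded in $L^1$ on the sides. Hence it is locally bounded there, and then also inside. This is the second bound.

Let $s$ be the length of the image of the upper side over $[\xi_0-1,\xi_0]$. Jensen's inequality gives $s\ge\rho(\xi_0)/C$. Put $q_0=q(\xi_0)$. By (5.2), $|Z|\le Cq_0$ at the right end of this arc. Along the arc, the derivative of $|Z|^2$ with respect to length is

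$$\tfrac2\beta\big(q+\operatorname{Re}(Fe^{i\theta})\big)\ge-\tfrac2\beta|F|\ge-Cq_0 .$$

So $|Z|^2\le Cq_0^2+Cq_0s$ at the left end. Since $0\le\theta\le\gamma'$, the two ends are at least $s\cos(\gamma'/2)$ apart. Hence $s\le Cq_0$. $\square$

**Lemma 5.3.** *Let $(Z_j,F_j)$ be convex solutions on intervals which eventually contain the $2$-neighborhood of each compact subset of an open interval $I$. Suppose that $\rho_j(\xi_0)\simeq1$ and $q_j(\xi_0)\le C$ for some $\xi_0\in I$. Then a subsequence converges smoothly, locally up to the sides, to a convex solution on $I$.*

*Proof.* By (5.3), $|q_\xi|\le(\beta+1)|Z'|$. Together with Lemma 5.2 and (5.2), this gives local bounds for $Z_j,Z_j',F_j,W_j,q_j,1/q_j$ and $\partial_\xi q_j$. Along a subsequence, $Z_j$ and $q_j$ converge locally uniformly, and the monotone functions $\theta_j$ converge pointwise.

The limit of $F_j$ is locally bounded and has boundary values $\beta\bar Z-qe^{-i\theta}$. By (F2), $\theta$ has no jumps. So $\theta_j$ converges locally uniformly, and by (F1), $1/Z_j'$ is locally bounded in every $L^r$.

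On the upper side, (5.2) and (5.3) give

$$F'Z'=\ell_1|Z'|^2+iq|Z'|\theta_\xi .$$

For our sequence this is locally bounded in $L^1$, with bounded real part. By (F1), $F_j'Z_j'$, and hence $F_j'$, is locally bounded in every $L^r$. Thus $(Z_j,F_j)$ is locally bounded in $C^{1/2}$. The relations $\arg Z'=\arg G$ and $\operatorname{Re}(F'Z')=\ell_1|Z'|^2$ now improve a $C^{m,1/2}$ bound to a $C^{m+1,1/2}$ bound, for every $m$. $\square$

The next lemma says that surface particles do not reach the left end in finite time.

**Lemma 5.4.** *A convex solution on $(-\infty,\xi_0)$ satisfies $\tau\to-\infty$ as $\xi\to-\infty$.*

*Proof.* Suppose that $\tau$ stays bounded. By (5.3), $G$ tends to some $G_0\ne0$ along the upper side. The length $\int q\,d\tau$ is finite, so $Z$ and $F$ converge along this side. Also $\int_{-\infty}\rho\,d\xi<\infty$, by the lower bound on $s$ in the proof of Lemma 5.2.

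By Lemma 5.2, $Z$ and $F$ grow at most exponentially. They are therefore bounded near the left end, by the Phragmén–Lindelöf principle. By (F2) and symmetry, they converge uniformly to real limits. Hence $G_0>0$, and $G\to G_0$ and $\arg Z'\to0$ uniformly.

Let $U=\frac\beta2|Z|^2-\operatorname{Re}W$. Then $U_\xi-iU_\eta=\bar GZ'$ and $\Delta U=2\beta|Z'|^2$, while $U_\eta=0$ on the sides. So the flux $Q(\xi)=\int U_\xi\,d\eta$ satisfies

$$Q\simeq\rho,\qquad Q'=2\beta\int|Z'|^2d\eta\le C\rho^2$$

near $-\infty$. Thus $(\ln Q)'$ is integrable, and $\rho$ is bounded below. This contradicts the integrability of $\rho$. $\square$

### 5.3. The problem with caps

In this subsection we assume $k\mu<1$. For $L\geq10$, let $D_L$ be the rectangle $-L\le\xi\le0$, $|\eta|<\pi/2$, together with two caps of fixed shape. We choose the caps so that $D_L$ is smooth, convex and symmetric about the real axis. Let $D_\infty=\bigcup_LD_L$. On the upper half of $\partial D_L$ we have $T_1\ge0$, and $T_2\ge0$ where $\xi\le0$.

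We look for smooth solutions of (3.3) on all of $\partial D_L$, with $Z'\ne0$ and

$$Z(0)=1,\qquad Z'(0)=\lambda\in(0,\mu],\qquad\Gamma(0)=\delta>0 .$$

For such a solution $p\ge0$, by (5.1). We call it *admissible* if

$$\operatorname{Im}H\ge0\qquad\text{for }\eta\ge0,\tag{5.9}$$

$$|Ze^{-\lambda w}-1|\le\varepsilon,\qquad|\delta^{-1}\Gamma e^{(1-k)\lambda w}-1|\le\varepsilon\qquad\text{for }\xi\ge-3.\tag{5.10}$$

Here $\delta\le\varepsilon$, and $\varepsilon$ is small, depending on $k,\mu,\gamma'$.

**Lemma 5.5.** *An admissible solution has $\ell\in B$ on the upper half of $\partial D_L$, and $\theta_\sigma\ge0$ where $\xi\le0$. It satisfies $|\arg Z'|\le\gamma'$ in $D_L$, and it is a convex solution on $(-L,0)$.*

*Proof.* On the part of the boundary where $\xi\ge-3$, (5.10) gives

$$\theta=\lambda\eta+O(\varepsilon),\qquad|\ell|\simeq\delta,\qquad\arg\ell=k\lambda\eta+O(\varepsilon).\tag{5.11}$$

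Since $k\mu<1$, we have $M>0$ there. By (5.9), $\ell_2\ge0$ on the upper half of the boundary. Hence (5.6) gives $bM_\sigma\le(2\beta-1)T_1M$ on the part of it where $\xi\le0$. Integrating backward from $\xi=0$ shows that $M>0$. So $\ell\in B$.

By (5.3), $\theta$ increases from $0$, at the left end of the axis, to $\theta(0)\le\gamma+O(\varepsilon)$. The remaining assertions follow from the maximum principle, applied to $\arg Z'$ and to the real and imaginary parts of $\Gamma Z'$. $\square$

**Lemma 5.6.** *As $\delta\to0$ and $L\to\infty$, admissible solutions satisfy*
$$Z-e^{\lambda w}\to0,\qquad\delta^{-1}\Gamma-e^{(k-1)\lambda w}\to0,$$
*uniformly on bounded subsets of $\overline D_\infty$ and uniformly in $\lambda\in(0,\mu]$.*

*Proof.* It suffices to consider a sequence with $\delta_j\to0$, $L_j\to\infty$ and $\lambda_j\to\lambda$. By Lemma 5.2 and (5.10), $F_j/\delta_j$ is locally bounded. The functions $Y_j=Z_j'/\lambda_j$ are locally bounded in $L^4$ on the boundary and on segments. This follows from Lemma 5.2 for $\xi\le-2$, and from (5.11) and (F1) for $\xi\ge-2$. So $Z_j$ is locally bounded in $C^{1/2}$, and we may assume that $Z_j\to Z$ locally uniformly.

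The limit has no zeros on $\partial D_\infty$. Indeed, $Z=1$ if $\lambda=0$. If $\lambda>0$, we use (5.10), the bound $\rho_j\le Cq_j$, and $G_j\to\beta Z$. Hence $\theta_j$ converges locally uniformly. By (F1), we may assume that $Y_j^{\pm1}\to Y^{\pm1}$ locally in every $L^r$. We have $Z'=\lambda Y$, and $Z/Y$ is real on the boundary.

In particular, $\arg Y=\arg Z$ is constant on the upper side. Reflection and (5.8) then give

$$Z/Y=O\big(|\xi|e^{2\gamma'|\xi|/\pi}\big)=o(e^{2|\xi|})\qquad\text{as }\xi\to-\infty .$$

The function $\operatorname{Im}(Z/Y)$ vanishes on the boundary of the upper half of $D_\infty$, a region of width $\pi/2$. By the Phragmén–Lindelöf principle it vanishes identically. So $Z=Y=e^{\lambda w}$.

Next put $g_j=\beta Z_jF_j-(2\beta-1)W_j$, so that $\operatorname{Re}g_j=\frac12|F_j|^2$ on the boundary. This condition and $W_j'=F_jZ_j'$ show that $W_j/\delta_j$ is locally bounded in $C^{1/2}$. For a smooth cutoff $\chi$, (F1) gives

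$$\|\chi F_j\|_{C^{1/2}}\le C\|\chi g_j\|_{C^{1/2}}+C\delta_j\le C\big\|\chi|F_j|^2\big\|_{C^{1/2}}+C\delta_j\le C\delta_j\|\chi F_j\|_{C^{1/2}}+C\delta_j .$$

So, along a subsequence, $F_j/\delta_j$ and $g_j/\delta_j$ converge locally uniformly, to $F$ and $g$ say. We have $\operatorname{Re}g=0$ on $\partial D_\infty$.

The function $(\beta-1)FY=(\beta-1)FZ$ is positive and nondecreasing on the axis. By Lemma 5.2 it is bounded in $D_\infty$. Thus $g$ grows at most linearly, and so $g=0$. Differentiating gives $(ZF)'=k\lambda ZF$, whence $(\beta-1)F=e^{(k-1)\lambda w}$. $\square$

**Proposition 5.7.** *For each small $\varepsilon$ there is $\delta_0>0$ such that, if $\delta\le\delta_0$ and $L\ge1/\delta_0$, an admissible solution with $\lambda=\mu$ exists.*

*Proof.* By Lemma 5.6, we can choose $\delta_0$ so that admissible solutions satisfy (5.10) strictly. Constants in this proof may depend on $\delta$ and $L$.

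*The fixed point equation.* Let $\mathcal X$ be the space of pairs $(Z,F)\in C^{1/2}(\overline D_L)$ that are holomorphic and real on the axis. Let $\mathcal O$ be the open set of pairs for which $G=\beta Z-\bar F$ has no zero on the boundary and has a continuous argument $\theta$ there which is odd in $\eta$.

For $(Z,F)\in\mathcal O$, let $Y$ be the zero-free holomorphic function with $Y(0)=1$ and $\arg Y=\theta$ on the boundary. Let $V$ be the holomorphic solution of

$$\operatorname{Re}(GTV)=\operatorname{Re}(\Gamma YT)\qquad\text{on }\partial D_L.\tag{5.12}$$

To see that $V$ exists and is unique, let $\Psi$ map $D_L$ conformally onto the unit disc, with $\Psi(0)=0$ and $\Psi'(0)>0$. On the boundary $GT=mJ$, where $J=-iY\Psi/\Psi'$ and $m>0$ is even in $\eta$. So (5.12) prescribes $\operatorname{Re}(JV)$, and the datum is odd in $\eta$. Exactly one holomorphic function with this real part vanishes at $0$, which is the only zero of $J$. By uniqueness, $V$ is real on the axis.

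Define

$$\mathcal K(Z,F)=\Big(\int_0^wY,\ \int_0^wV\Big),\qquad u_0=\Big(1,\frac{\delta}{\beta-1}\Big).$$

The map $\mathcal K$ is continuous from $\mathcal O\cap C^{m,1/2}$ to $C^{m+1,1/2}$ for each integer $m\ge0$. So it is locally compact, solutions of $u=u_0+\lambda\mathcal K(u)$ are smooth, and all these topologies agree on the solution set.

For $\lambda>0$, a solution satisfies $G=bZ'$ with $b>0$. By (5.1) and (5.12), $p$ is constant on the boundary. We choose the real constant in $W$ to make it zero. Let $\mathcal S$ consist of $(0,u_0)$ and the admissible solutions.

*The set $\mathcal S$ is relatively open.* Only (5.9) needs attention. At $u_0$ we have $Y=1$ and $V=\delta/G(0)$. So, for solutions near $(0,u_0)$, the function $H'/\lambda$ is uniformly close to the positive constant

$$\beta\delta\Big(1+\frac{\beta-1}{G(0)}\Big)=(2\beta-1)\delta+O(\delta^2).$$

This gives (5.9).

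For an admissible solution, consider the smooth function $h=\eta^{-1}\operatorname{Im}H\ge0$. It satisfies $h_{\xi\xi}+h_{\eta\eta}+2\eta^{-1}h_\eta=0$. Thus it is harmonic on the smooth solid in $\mathbb R^4$ obtained by rotating $D_L$ about the axis. By (5.5),

$$\partial_Nh=(c_1-h)\,T_1/\eta+c_2h$$

with continuous coefficients $c_1>0$ and $c_2$. Here $T_1/\eta$ is bounded and nonnegative, and it is positive on the flat sides. So $h\not\equiv0$, and $\partial_Nh\ge0$ at any boundary zero of $h$. By Hopf's lemma, $h>0$ on $\overline D_L$. This is an open condition.

*The set $\mathcal S$ is compact.* Take a sequence of admissible solutions. As in Lemmas 5.2 and 5.6, $Y_j$ is bounded in $L^4(\partial D_L)$; the subharmonicity argument also applies on the left cap, since $\theta_\sigma\ge0$ there. By (5.3) and (5.10), $Z_j$ and $q_j$ are bounded and equicontinuous. The functions $F_j$ are bounded, because $|\Gamma|\le q$ on the boundary.

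We claim that $q_j\ge c>0$. For $\xi\ge0$ this follows from (5.10). For $\xi\le0$ there are two cases.

- If $\beta<1$, then (5.4) gives $q\ge|\Gamma|\ge|\Gamma(i\pi/2)|\ge c$.
- If $\beta>1$, then (5.2) gives $q\ge(\beta-1)|Z|$. It also shows that $Z/Z'$ lies in a fixed sector $|\arg|\le\chi_0<\pi/2$ on the boundary, and hence inside. So $|Z'/Z|\le C\operatorname{Re}(Z'/Z)$, and the mean value property bounds $Z'/Z$ in $L^1(\partial D_L)$. Thus $|Z|\ge c$.

By (5.3), the bounded functions $\theta_j+C\int|Z_j'|\,d\sigma$ are now nondecreasing. A subsequence of $\theta_j$ therefore converges pointwise to a function with one-sided limits, whose jumps are at most $2\gamma'<2\pi$. By (F2), applied to the limit of $F_j$, there are no jumps. So the convergence is uniform.

By (F1), $Y_j^{\pm1}$ and then $V_j$ are bounded in every $L^r$. A subsequence of $(Z_j,F_j)$ thus converges in $C^{1/2}$ to a point of $\mathcal O$, and the limit gives a point of $\mathcal S$.

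Theorem 5.1 finishes the proof. $\square$

### 5.4. Removing the caps

Now let $k\mu\le1$.

**Proposition 5.8.** *There is a convex solution on $\mathbb R$ for which $\tau$ ranges over $\mathbb R$ and*

$$|1-\ell|\le e^{\tau/2}\quad(\tau\le0),\qquad|\ell|+|\theta-\gamma|\le Ce^{-\tau/2}\quad(\tau\ge0).\tag{5.13}$$

*If $\beta>1$, then also $\arg\ell\le k\gamma$.*

*Proof.* Choose $\mu_j<\mu$ with $\mu_j\to\mu$, and correspondingly small $\varepsilon_j\to0$. We use the solutions of Proposition 5.7 with $\lambda=\mu_j$. By Lemma 5.6, we can fix $\delta_j$ so that, for all large $L$,

$$E<1\ \text{ on }[-j,0],\qquad q(-2)/q(-j)\ge\tfrac12e^{\mu_j(j-2)}.\tag{5.14}$$

For fixed $j$, (5.11) bounds $E(0)$ below, independently of $L$. By Lemma 5.3, along a sequence $L\to\infty$ the solutions converge on $(-\infty,-3)$. Lemma 5.4 and (5.19) then show that $E$ takes the value $1$ at a point $\xi_j^*<-j$ which stays bounded along this sequence. Fix $L=L_j$ with $\xi_j^*>-L_j+j$, and normalize $\tau(\xi_j^*)=0$. Since $\dot q\le\beta q$, (5.14) shows that $\tau(-2)\to\infty$ as $j\to\infty$.

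We have $|\ell|^2\le E\le|1-\ell|^{-2}$. So (5.19) gives the bounds on $\ell$ in (5.13). For large $\tau$, (5.2) yields

$$(\ln Z)^{\displaystyle\cdot}=G/Z=\beta+O(e^{-\tau/2}).\tag{5.15}$$

Hence $|\theta-\theta(0)|\le Ce^{-\tau/2}$ for $\xi_j^*\le\xi\le0$, with $C$ independent of $j$. By (5.11), $\theta(0)\to\gamma$. If $\beta>1$, then (5.20) and (5.11) give $\arg\ell\le\arg\Xi\le k\gamma+o(1)$.

Fix $\tau_0>1$ so large that, for large $j$, we have $\theta\ge\gamma/2$ and $\ell_1\le\beta/2$ wherever $\tau\ge\tau_0-1$. Let $\xi_j'$ and $\xi_j$ be the points where $\tau=\tau_0-1$ and $\tau=\tau_0$. Since $1/b=|Z'|/q\le C$ by (5.7), we have $\xi_j\to-\infty$. By (5.3), (5.7) and (5.8),

$$(1-e^{-\beta/2})\,q(\xi_j)\le q(\xi_j)-q(\xi_j')\le C\int_{\xi_j'}^{\xi_j}\rho\,d\xi\le C\rho(\xi_j).$$

Translate $\xi_j$ to $0$, and divide $Z$ and $F$ by $\rho(\xi_j)$. Lemma 5.3 gives a limit which is a convex solution on $\mathbb R$, with $\tau(0)=\tau_0$. The stated inequalities pass to the limit. By Lemma 5.4, $\tau\to-\infty$ at the left end. At the right end $\rho\to\infty$ by (5.8), so $q\to\infty$ and $\tau\to\infty$. $\square$

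### 5.5. The two ends of the profile

*Proof of Theorem 3.1.* We use the solution of Proposition 5.8.

*The shape.* As $\xi\to-\infty$ along the upper side, (5.2), (5.3) and (5.13) give

$$q\simeq e^{(\beta-1)\tau},\qquad(\beta-1)Z/G\to1,\qquad\bar F/Z=1+O(e^{\tau/2}).\tag{5.16}$$

In particular, $F$ is not constant. By (5.1) and Hopf's lemma, $p>0$ inside and $a>0$ on the sides. So $\theta_\xi>0$.

We claim that $\theta(-\infty)=0$. Suppose that $\theta(-\infty)>0$.

- If $\beta<1$, then (5.8) shows that $\rho$ decays exponentially as $\xi\to-\infty$. Then $q$ is bounded, contrary to (5.16).
- If $\beta>1$, then $\arg\Gamma=\arg\ell-\theta$ has a negative limit. So $\Gamma(\xi)\to\infty$ by (5.8), contrary to $|\Gamma|\le q\to0$ and (5.7).

Hence $\arg Z'\to0$ uniformly at the left end, and $0<\arg Z'<\gamma$ in the upper half of the strip. This half is convex, and $\operatorname{Re}(e^{-i\gamma/2}Z')>0$ on its closure. So $Z$ is injective there. For $\eta>0$, the function $\operatorname{Im}Z$ is positive near the left end and increases with $\xi$. Thus $Z$ is injective on the whole strip.

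Near the left end, $\rho\simeq\operatorname{Im}Z(\xi+i\pi/2)=o(q)$, so $(\beta-1)Z/q\to1$ uniformly in $\eta$. That is, $Z\to0$ if $\beta>1$, and $\operatorname{Re}Z\to-\infty$ if $\beta<1$.

For $\xi\ge0$, $\rho$ grows exponentially, and $\rho\le Cq\le Ce^{\beta\tau}$. So $\tau\ge c\xi-C$, and $\gamma-\theta$ decays exponentially in $\xi$. The bounded harmonic function $\arg Z'-\mu\eta$ then decays exponentially as well. With (5.7), this shows that

$$\rho\simeq e^{\mu\xi},\qquad Ze^{-\mu w}\to\text{a positive constant, uniformly as }\xi\to+\infty.\tag{5.17}$$

The image of the strip is therefore the region bounded by the images of its two sides. These are the curves $x=X(|y|)$ with $X'=\cot\theta$. We show next that $y$ decreases to $0$ along the upper curve, which completes the proof of part 1.

*The jet.* Near the left end, $f/z$ is bounded by (5.7), and it tends to $1$ on both sides by (5.16). By (F2) it tends to $1$ uniformly. Let $Q(x)=\int_0^{y(x)}\operatorname{Re}G\,dy$. The field $G$ has divergence $2\beta$ and is tangent to the surface and to the axis. Therefore

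$$Q'(x)=2\beta y(x),\qquad Q(x)=(\beta-1)\,x\,y(x)\,(1+e(x)),\qquad e(x)\to0.\tag{5.18}$$

Integration gives $y=|x|^{\frac{\beta+1}{\beta-1}+o(1)}$.

By this and (5.16), $f/z-1$ tends to zero like a power of $|x|$ on the surface. The same holds inside. Indeed, seen from the section at $x$, the two ends of the part of the jet between $x/2$ and $2x$ have harmonic measure at most $C\exp(-c|x|/\max y)$. So $e(x)/x$ is integrable at this end. Integrating (5.18) again gives (3.4), because $\frac{\beta+1}{\beta-1}=\frac{3-k}{k-1}$. This proves part 2.

For $0<k<1$ this exponent is less than $-3$. In all cases, then, $1+|f|^2$ is integrable on the image of $\{\xi<\xi_1\}$, for every $\xi_1$.

*The far field.* Let $\xi\ge0$. If $\beta>1$, the bound $\arg(\Gamma Z')=\arg\ell\le k\gamma$, together with (5.8) and (5.17), gives $|F|\le Ce^{(k-1)\mu\xi}$. If $\beta<1$, then $F$ is bounded, by (5.4). In both cases

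$$|F|^2\le Ce^{\kappa\xi}\qquad\text{for some }0<\kappa<k\mu\le1,$$

and $\kappa$ can be taken arbitrarily small if $\beta<1$.

Let $g=\beta ZF-(2\beta-1)W$. Then $\operatorname{Re}g=p+\frac12|F|^2$ is a positive harmonic function on the strip, with boundary values $\frac12|F|^2$. Its Poisson representation gives, on the real axis,

$$g(\xi)=c_0e^\xi+O(e^{\kappa\xi})\quad\text{as }\xi\to+\infty,\qquad c_0\ge0 .$$

In terms of the real variable $z\simeq e^{\mu\xi}$, the definition of $g$ reads

$$\frac d{dz}\big(z^{-k}W\big)=\frac{g}{\beta z^{k+1}}\ge0 .$$

The function $z^{-k}W$ is bounded above. For $\beta>1$ this follows from the bound on $F$, and for $\beta<1$ from $F<0$ on the axis. Since $k\mu\le1$, we conclude that $c_0=0$. Hence

$$W=c_1z^k+O(z^{\kappa/\mu}),\qquad zf=kc_1z^k+O(z^{\kappa/\mu}).$$

It remains to show that $(\beta-1)c_1>0$. Since $\Gamma Z'$ is positive and nondecreasing on the axis, $(\beta-1)W\to+\infty$.

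If $\beta>1$, the increasing function $z^{-k}W$ is eventually positive, so $c_1>0$.

If $\beta<1$, then $c_1\le0$. Suppose that $c_1=0$. Then $F\to0$ on the axis, and also on the sides by (5.7). The Poisson representation gives $g\to0$. Consequently

$$W=-\beta^{-1}z^k\int_z^\infty g\,\zeta^{-k-1}d\zeta\to0,$$

which contradicts $W\to-\infty$.

By (5.7) and (5.17), $z^{1-k}f$ is bounded near the right end of the strip. It converges along the axis, so by Montel's theorem it converges in every closed subsector. Finally, replacing $(\Omega,f)$ by $(\Lambda\Omega,\Lambda f(\cdot/\Lambda))$ multiplies $c_1$ by $\Lambda^{2-k}$. We may therefore arrange that $kc_1=1/(k-1)$. This proves part 3. $\square$

*Proof of Theorem 3.2.* The equations and (1.2) follow from (3.2) and part 1 of Theorem 3.1. Part 1 also gives the convergence of $\mathbf 1_{\Omega(t)}$.

By part 3, $\mathbf v(\cdot,t)\to\mathbf v_0$ pointwise in $S_\mu$. On the dilate of the first set in part 3, we have $|\mathbf v|\le C|z|^{k-1}\in L^2_{\rm loc}$. The dilate of the second set has area $O(t^{2\beta})$ and carries energy $O(t^{4\beta-2})$, and both tend to zero. Dominated convergence gives the limit in $L^2_{\rm loc}$.

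A particle on the upper surface has position $t^\beta Z$, with $Z$ evaluated at $\tau=\text{const}-\ln t$. By (5.13) and (5.15), it converges to a point of the ray $\arg z=\gamma$ as $t\downarrow0$. The lower surface is symmetric, and the tip of the cusp, if there is one, stays at the origin. $\square$
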